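# Rigidity of the truth-table, weak truth-table, bounded truth-table and arithmetic degrees

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kjos-Hanssen proved that an automorphism of the truth-table or weak truth-table degrees is trivial if it is induced by a Baire measurable function. We remove this hypothesis: both structures are rigid in ZFC. More generally, for a broad class of reducibilities, two degree structures are isomorphic only if the reducibilities coincide, and then the isomorphism is the identity. We also prove that the bounded truth-table degrees and the arithmetic degrees are rigid.

## 1. Introduction

A partial order is *rigid* if its only automorphism is the identity. We write $\mathcal D_{btt}$, $\mathcal D_{tt}$, $\mathcal D_{wtt}$ and $\mathcal D_a$ for the partial orders of the bounded truth-table, truth-table, weak truth-table and arithmetic degrees of all subsets of $\omega$.

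### Previous results

The many-one degrees have $2^{2^{\aleph_0}}$ automorphisms (Shore; see [1]). In 2026 OpenAI announced that the Turing degrees are rigid. The proof, in Marks's exposition [9], combines a coding lemma with the Slaman–Woodin theorem [11] that every automorphism of the Turing degrees is induced by an arithmetic function.

Anderson [1] proved that every automorphism of $\mathcal D_{tt}$ is the identity on a cone. The strongest rigidity results we know of for $\mathcal D_{tt}$ and $\mathcal D_{wtt}$ are due to Kjos-Hanssen [6]:

* An automorphism is the identity if it is induced on a comeager set by a continuous function. In particular this holds if it is induced by a Baire measurable function.
* Both structures are rigid under ZF + AD.

He proves the same for every reducibility given by an "admissible class" of functionals. Rigidity in ZFC is left open [6, Question 1.6]. His method does not apply to bounded truth-table or arithmetic reducibility, even for Baire measurable automorphisms [6, Remark 6.7].

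### New results

We work in ZFC and make no definability assumption on automorphisms.

**Theorem A.** *Each of $\mathcal D_{tt}$, $\mathcal D_{wtt}$, $\mathcal D_{btt}$ and $\mathcal D_a$ is rigid.*

The first two cases follow from a stronger theorem. The *closed iterative systems* defined in Section 2 include tt-reducibility, wtt-reducibility and every admissible class of [6].

**Theorem B.** *Let $r$ and $s$ be closed iterative systems, and let $\pi:\mathcal D_r\to\mathcal D_s$ be an order isomorphism. Then $\le_r$ and $\le_s$ are the same relation, and $\pi$ is the identity.*

**Corollary C.** *Every cone $\mathcal D_{tt}(\ge\mathbf c)$ is rigid, and cones with different bases are not isomorphic. The same holds for $\mathcal D_{wtt}$.*

### Method and credit

We first show that the graph of any isomorphism is covered by countably many Borel functions. One of them represents the isomorphism on a nonmeager set. That set need not have the Baire property, and it need not contain the sum of any two of its elements, so the argument of [6] does not apply to it. The transfer lemma (Lemma 3.3) gets around this by passing through a second function of the cover and then eliminating that function.

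The btt case needs an additional counting argument. The arithmetic case needs a different decoding, because iterating an arithmetic operator uses unboundedly many jumps.

The scheme of translating, iterating a shift and removing generic parameters comes from [9], as presented in [6]. The use of closed graphs and the axiomatic treatment of reducibilities come from [6]. Bounding an automorphism by coding sets into degrees is in the tradition of Nerode and Shore [8], and recovering all degrees from generic ones in that of Jockusch and Posner [4]. Section 6 uses versions of Mycielski's theorem [7] and of Kumabe–Slaman forcing [10]; see [2] for an earlier use of that forcing in $\mathcal D_a$. Apart from textbook facts, everything we need is proved below.

## 2. Preliminaries

A *real* is an element of $2^\omega$. We write $X+Y$ for coordinatewise addition modulo 2, $X\wedge Y$ for the coordinatewise product, and $0$ for the zero real. For a string $\sigma$, concatenation is written $\sigma X$, and $[\sigma]$ is the set of reals extending $\sigma$. The set $N_k=[0^k]$ is a subgroup.

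Fix a computable bijective pairing with $\langle n,a\rangle\ge n$. A tuple of reals used as an oracle is identified with its join.

### Category

We use the following standard facts [5, §8].

* A nonmeager Borel set is comeager in some basic open set.
* A Borel function has a continuous restriction to some dense $G_\delta$ set.
* The Kuratowski–Ulam theorem. It implies that a finite product of nonmeager sets is nonmeager, whether or not the factors have the Baire property.

Call a set *thick* if it is nonmeager in every nonempty open set. If $S$ is any nonmeager set, then $\{X:\sigma X\in S\}$ is thick for some $\sigma$. Otherwise the basic open sets in which $S$ is meager would have dense union, and $S$ would be meager.

### Systems of reductions

A *tt-functional* is a total computable map $\Phi:2^\omega\to2^\omega$. Equivalently, from $n$ one can compute finitely many positions and a truth table that gives $\Phi(X)(n)$ from the bits of $X$ at those positions. It is a *btt-functional* if the number of positions can be bounded independently of $n$.

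**Definition.** A *system* is a countable set $r$ of partial Borel maps $2^\omega\to2^\omega$, with Borel domains, such that:

1. every btt-functional belongs to $r$;
2. for $\Phi,\Psi\in r$, the maps $\Phi\circ\Psi$ and $X\mapsto\Phi(X)\oplus\Psi(X)$ have extensions in $r$.

The system is *closed* if each member has closed domain and is continuous on it. It is *iterative* if, for each $\Theta\in r$ and each btt-functional $\Psi$, the partial map
$$X\mapsto\big(\Psi(\Theta^m(X))(0)\big)_{m\in\omega}$$
has an extension in $r$.

Write $A\le_r B$ if $A=\Phi(B)$ for some $\Phi\in r$. An equation involving partial maps always includes the assertion that its terms are defined. The relation $\le_r$ is a Borel preorder in which each real has countably many predecessors. Its degree structure $\mathcal D_r$ has least element $\deg_r 0$ and joins given by $\oplus$.

**Examples.** The btt-functionals form a closed system, and the tt-functionals form a closed iterative system. The arithmetic operators $X\mapsto\{n:\varphi(n,X)\}$ form a system, denoted $a$.

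For wtt-reducibility, take an oracle machine and a computable use bound. Restrict the machine to those oracles on which it computes a real while obeying the bound. For each input this is a clopen condition, so the domain is closed. Use bounds compose and iterate computably, so these maps form a closed iterative system.

Every admissible class in the sense of [6, Definition 6.1] is, by its definition, a closed iterative system.

**Lemma 2.1 (removing parameters).** *Let $r$ be closed or let $r=a$. If $B\le_r X\oplus\bar G$ for a nonmeager set of $\bar G\in(2^\omega)^d$, then $B\le_r X$.*

*Proof.* By joining the tuple we may assume $d=1$. For some $\Phi\in r$, the Borel set $\{G:\Phi(X\oplus G)=B\}$ is nonmeager, hence comeager in some $[\sigma]$.

If $r$ is closed, this set is closed. It therefore contains the computable real $\sigma0^\omega$, and $B\le_r X$.

If $r=a$, let $\varphi$ define $\Phi$. Then $n\in B$ if and only if $\varphi(n,X\oplus G)$ holds for comeager many $G\in[\sigma]$. For each fixed formula, this relation between $\sigma$ and the number variables is arithmetic in $X$, as in Feferman [3]. Indeed, the atomic case is clear, and conjunction and $\forall$ commute with "for comeager many". Finally, $\neg\psi$ holds comeagerly in $[\sigma]$ exactly when $\psi$ holds comeagerly in no $[\tau]\subseteq[\sigma]$. ∎

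## 3. Arbitrary isomorphisms

Fix systems $r,s$ and an order isomorphism $\pi:\mathcal D_r\to\mathcal D_s$. For each real $X$, let $X^*$ be a representative of $\pi(\deg_r X)$. We take $0^*=0$. Then
$$A\le_r B\iff A^*\le_s B^*,\qquad (A\oplus B)^*\equiv_s A^*\oplus B^*.$$

Every real is $s$-equivalent to some $B^*$. So if $r$ is closed, Lemma 2.1 gives
$$C\le_s(X\oplus\bar G)^*\text{ for nonmeager many }\bar G\quad\Longrightarrow\quad C\le_s X^*.\tag{1}$$

A function $f:2^\omega\to2^\omega$ is *correct at $X$* if $f(X)\equiv_s X^*$. Let $S_f$ be the set of such $X$.

**Lemma 3.1 (covering).** *There are Borel sets $B_j$ and Borel functions $f_j:2^\omega\to2^\omega$, for $j\in\omega$, such that:*

1. *$f_j$ is injective on $B_j$ and is the identity off $B_j$;*
2. *for every $X$ there is $j$ such that $X\in B_j$ and $f_j$ is correct at $X$.*

*Proof.* For a real $A$, let $A_n(m)=A(\langle n,m\rangle)$ be its $n$th column. Let $A_{\ne n}$ be $A$ with that column replaced by zeros.

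The Borel set $\{(A,X):A_n\le_r X\oplus A_{\ne n}\}$ has countable sections in the coordinate $A_n$, so it is meager. By Kuratowski–Ulam we can fix $A$ such that
$$\mathcal C=\{X:\ A_n\not\le_r X\oplus A_{\ne n}\text{ for all }n\}$$
is comeager.

Put $C(X)(\langle n,m\rangle)=X(n)A_n(m)$. If $X(n)=1$, then $A_n\le_r C(X)$. If $X(n)=0$, then $C(X)\le_r X\oplus A_{\ne n}$. Hence, for $X\in\mathcal C$,
$$X(n)=1\iff A_n\le_r C(X)\iff A_n^*\le_s C(X)^*.\tag{2}$$

We next split an arbitrary real into two members of $\mathcal C$. Take decreasing dense open sets $O_i$ whose intersection lies in $\mathcal C$. There are only finitely many strings of each length. So we can choose consecutive finite intervals $I_i$ partitioning $\omega$, and a real $R$, such that every real agreeing with $R$ on $I_i$ lies in $O_i$. Let $K=\bigcup_i I_{2i}$ and $Q=A\oplus R\oplus K$.

Given any $X$, let $X_0$ agree with $X$ on $K$ and with $R$ off $K$. Let $X_1$ agree with $R$ on $K$ and with $X$ off $K$. Then $X_0,X_1\in\mathcal C$ and $C(X_i)\le_r X\oplus Q$.

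Suppose $Y\equiv_s X^*$. There are $\Phi_0,\Phi_1\in s$ with $\Phi_i(Y\oplus Q^*)=C(X_i)^*$. By (2),
$$X(n)=1\iff\begin{cases}A_n^*\le_s\Phi_0(Y\oplus Q^*)&\text{if }n\in K,\\ A_n^*\le_s\Phi_1(Y\oplus Q^*)&\text{if }n\notin K.\end{cases}$$
For fixed $\Phi_0,\Phi_1$, the right side defines a total Borel function of $Y$. Thus there is a countable family $\mathcal E$ of Borel functions such that $Y\equiv_s X^*$ implies $X=e(Y)$ for some $e\in\mathcal E$.

The same argument for $\pi^{-1}$ gives a countable family $\mathcal G$ of Borel functions such that $Y\equiv_s X^*$ implies $Y=g(X)$ for some $g\in\mathcal G$. Enumerate the pairs $(e,g)\in\mathcal E\times\mathcal G$. For the $j$th pair, let $B_j=\{X:e(g(X))=X\}$, and let $f_j$ be $g$ on $B_j$ and the identity elsewhere. ∎

Call a Borel function $f$ *good* if $S_f$ is thick. Define the *localization* $f^\sigma(X)=f(\sigma X)$. Since $\sigma X\equiv_r X$, the function $f^\sigma$ is correct at $X$ exactly when $f$ is correct at $\sigma X$. In particular, localizations of good functions are good.

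**Corollary 3.2.** *There is a good function whose restriction to some dense $G_\delta$ set is continuous and injective.*

*Proof.* Some $B_j\cap S_{f_j}$ is nonmeager. Choose $\sigma$ such that $\{X:\sigma X\in B_j\cap S_{f_j}\}$ is thick. Then $f_j^\sigma$ is good. The Borel set $B_j$ is comeager in $[\sigma]$, so $f_j^\sigma$ is injective on a comeager set. Being Borel, it is also continuous on a comeager set. ∎

For a tuple $\bar X=(X_1,\dots,X_d)$, write $f(\bar X)=(f(X_1),\dots,f(X_d))$.

**Lemma 3.3 (transfer).** *Let $f$ be good and let $Z$ be a real. Let $u:(2^\omega)^d\to2^\omega$ be continuous, with $u(\bar X)\le_r Z\oplus\bar X$ for all $\bar X$. Let $U_0\subseteq2^\omega$ and $V_0\subseteq(2^\omega)^d$ be nonempty and open. Then there are nonempty open sets $U\subseteq U_0$, $V\subseteq V_0$ and a map $\Theta\in s$ such that*
$$f\big(G+u(\bar X)+u(\bar X')\big)=\Theta\big(Z^*,f(G),f(\bar X),f(\bar X')\big)\tag{3}$$
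*for comeager many $(G,\bar X,\bar X')\in U\times V\times V$.*

*If $f$ is continuous and $s$ is closed, then (3) holds on all of $U\times V\times V$.*

When no parameter is mentioned, we take $Z=0$ and omit the argument $Z^*$.

*Proof.* Let $(G,\bar X)\in S_f^{d+1}\cap(U_0\times V_0)$ and put $W=G+u(\bar X)$. Then
$$W\le_r Z\oplus G\oplus\bar X,\qquad G\le_r Z\oplus W\oplus\bar X.$$
Choose $j$ such that $f_j$ is correct at $W$. There are $\Phi,\Psi\in s$ with
$$\begin{aligned}f_j(G+u(\bar X))&=\Phi\big(Z^*,f(G),f(\bar X)\big),\\ f(G)&=\Psi\big(Z^*,f_j(G+u(\bar X)),f(\bar X)\big).\end{aligned}\tag{4}$$

For fixed $(j,\Phi,\Psi)$, the set of *all* pairs $(G,\bar X)$ satisfying (4) is Borel. These countably many sets cover the nonmeager set $S_f^{d+1}\cap(U_0\times V_0)$. So one of them, $E$, is comeager in a nonempty open box $U\times V\subseteq U_0\times V_0$. Fix its $j,\Phi,\Psi$. Shrink the box so that $U=[\alpha]$ and the first $|\alpha|$ bits of $u$ are constant on $V$.

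Put $G'=G+u(\bar X)+u(\bar X')$. The map $(G,\bar X,\bar X')\mapsto(G',\bar X',\bar X)$ is a continuous involution of $U\times V\times V$. So for comeager many triples, both $(G,\bar X)$ and $(G',\bar X')$ lie in $E$.

Since $G'+u(\bar X')=G+u(\bar X)$, we can substitute the first equation of (4) for $(G,\bar X)$ into the second equation for $(G',\bar X')$. This gives
$$f(G')=\Psi\big(Z^*,\Phi(Z^*,f(G),f(\bar X)),f(\bar X')\big),$$
which has the form (3).

If $f$ is continuous and $s$ is closed, the triples satisfying (3) form a relatively closed dense subset of $U\times V\times V$. ∎

## 4. Closed systems

In this section $r$ and $s$ are closed.

**Lemma 4.1.** *There is a continuous injective good function.*

*Proof.* Take $f$ from Corollary 3.2. Lemma 3.3, with $u$ the identity, gives $[\alpha]$, $V$ and $\Theta$ such that
$$f(G+X+X')=\Theta(f(G),f(X),f(X'))$$
for comeager many triples in $[\alpha]\times V\times V$.

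Fix an output position $p$. The domain of $\Theta$ is compact. So for some $m$, bit $p$ of its output depends only on the first $m$ bits of its three arguments. Choose $[\beta]\subseteq V$, with $k=|\beta|\ge|\alpha|$, such that $f(X)\restriction m$ is constant on a comeager subset of $[\beta]$. On a comeager subset of $[\alpha]\times[\beta]\times[\beta]$, the bit $f(G+X+X')(p)$ then depends only on $G$.

By Kuratowski–Ulam, for comeager many $G\in[\alpha]$ there is $X'\in[\beta]$ such that $X\mapsto f(G+X+X')(p)$ is constant on a comeager subset of $[\beta]$. This says that $f(\cdot)(p)$ is constant on a comeager subset of $G+N_k$. Every coset of $N_k$ inside $[\alpha]$ contains such a $G$. Hence $f(\cdot)(p)$ agrees with a continuous function on a comeager subset of $[\alpha]$.

As $p$ was arbitrary, $f^\alpha$ agrees on a comeager set with a continuous function $g:2^\omega\to2^\omega$. This $g$ is good, and it is injective on some comeager set $D$.

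Apply Lemma 3.3 to $g$, obtaining new $U,V,\Theta$ for which the identity holds everywhere. If $X,X'\in V$ and $g(X)=g(X')$, then for all $G\in U$,
$$g(G+X+X')=\Theta(g(G),g(X),g(X))=g(G).$$
Choosing $G\in U\cap D\cap(D+X+X')$ shows that $X=X'$. So $g$ is injective on $V$, and a localization of $g$ is as required. ∎

Define two additive btt-functionals by
$$L(T)(\langle n,a\rangle)=T(\langle n,a+1\rangle),\qquad M(T)(n)=T(\langle n,0\rangle).$$
Thus $L$ shifts every column, and $M$ reads the first entry of every column.

**Lemma 4.2.** *Let $f$ be continuous and good. There are a string $\alpha$, of length $k$ say, nonempty open sets $O_L,O_M$, and maps $\Theta_L,\Theta_M\in s$ such that, for $\Lambda\in\{L,M\}$,*
$$f(G+\Lambda(T))=\Theta_\Lambda\big(f(G),f(H),f(H+T),f(P)\big)\tag{5}$$
*whenever $G,H\in[\alpha]$, $P\in O_\Lambda$ and $T,\Lambda(T)\in N_k$.*

*Proof.* The conclusion for a given $\Lambda$ persists when $\alpha$ is extended. So it suffices to obtain it for one $\Lambda$, with $[\alpha]$ inside a prescribed nonempty open set $W$.

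Apply Lemma 3.3 with $u=\Lambda$ and $V_0=W$. By additivity, we get $U_1$, $V_1\subseteq W$ and $\Theta'$ such that
$$f(P+\Lambda(T))=\Theta'(f(P),f(H),f(H+T))$$
for $P\in U_1$ and $H,H+T\in V_1$.

Apply it again with $u$ the identity, $U_0=V_1$ and $V_0=U_1$. We get $U_2\subseteq V_1$, $V_2\subseteq U_1$ and $\Theta''$ such that
$$f(G+P+P')=\Theta''(f(G),f(P),f(P'))$$
for $G\in U_2$ and $P,P'\in V_2$.

Choose $\alpha,\beta$ of the same length $k$ with $[\alpha]\subseteq U_2$ and $[\beta]\subseteq V_2$. Put $O_\Lambda=[\beta]$ and substitute $P'=P+\Lambda(T)$. ∎

So far we know the degree of $f(Z)$ only for $Z$ in a thick set. The next lemma bounds it for every $Z$.

**Lemma 4.3.** *There is a continuous injective good function $f$ such that $f(Z)\le_s Z^*$ for all $Z$.*

*Proof.* Take $f$ from Lemma 4.1, write $S=S_f$, and apply Lemma 4.2. It suffices to prove $f(Z)\le_s Z^*$ for $Z\in[\alpha]$, since then $f^\alpha$ is as required.

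Fix $Z\in[\alpha]$ and $G\in S\cap[\alpha]$, and put $T=G+Z\in N_k$. Define
$$u(X)(\langle n,a\rangle)=T(n)X(a).$$
Apply Lemma 3.3 to $u$, with parameter $T$ and $U_0=[\alpha]$, obtaining $U$ and $V$. Choose any
$$H\in S\cap U,\qquad X\ne X'\text{ in }S\cap V,\qquad P\in S\cap O_L,\qquad P'\in S\cap O_M.\tag{6}$$
Let $Q=Z\oplus G\oplus H\oplus X\oplus X'\oplus P\oplus P'$. Then $T^*$ and the values of $f$ at $G,H,X,X',P,P'$ are all $\le_s Q^*$.

Put $W_m=L^m(u(X)+u(X'))$, so that
$$W_m(\langle n,a\rangle)=T(n)\cdot(X+X')(a+m).$$
Since $T\in N_k$ and $\langle n,a\rangle\ge n$, every $W_m$ lies in $N_k$. By (3), $f(H+W_0)\le_s Q^*$. By (5),
$$f(H+W_{m+1})=\Theta_L\big(f(H),f(H),f(H+W_m),f(P)\big).$$
By induction, $f(H+W_m)\le_s Q^*$ for each $m$.

Choose $m$ with $X(m)\ne X'(m)$. Then $M(W_m)=T$, and (5) gives
$$f(Z)=f(G+T)=\Theta_M\big(f(G),f(H),f(H+W_m),f(P')\big)\le_s Q^*.$$

The tuples in (6) form a nonmeager set, namely a product of nonmeager sets with a nowhere dense set removed. So (1) gives $f(Z)\le_s(Z\oplus G)^*$. This holds for every $G\in S\cap[\alpha]$, and a second use of (1) gives $f(Z)\le_s Z^*$. ∎

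**Proposition 4.4.** *If $s$ is iterative, then $Z\le_s Z^*$ for every $Z$. If $s$ is the system of btt-functionals, then $Z\le_{tt}Z^*$ for every $Z$.*

*Proof.* Take $f$ from Lemma 4.3 and apply Lemma 4.2 to this $f$. Let $A=\alpha0^\omega$, and let $P\in O_L$ be computable. Then $f(A),f(P)\le_s0$, so some $\Theta\in s$ extends the map
$$Y\mapsto\Theta_L(f(A),f(A),Y,f(P)).$$

Since $f$ is a continuous injection of a compact space, a fixed finite set of bits of $f(X)$ determines $X(\langle k,0\rangle)$. So there is a btt-functional $\Psi$ with $\Psi(f(X))(0)=X(\langle k,0\rangle)$ for all $X$.

Given $Z$, define $T_m$ by $T_m(\langle k,a\rangle)=Z(a+m)$, with all other columns zero. Then $T_m\in N_k$ and $L(T_m)=T_{m+1}$. By (5),
$$\Theta(f(A+T_m))=f(A+T_{m+1}).$$
Put $Y=f(A+T_0)$. Then $Y\le_s(A+T_0)^*\le_s Z^*$, and for every $m$,
$$\Psi(\Theta^m(Y))(0)=(A+T_m)(\langle k,0\rangle)=Z(m).$$

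If $s$ is iterative, this shows $Z\le_s Y$. If $s$ consists of the btt-functionals, the displayed decoding is a total computable functional, so $Z\le_{tt}Y$. ∎

**Proof of Theorem B.** Apply Proposition 4.4 to $\pi$ and to $\pi^{-1}$. Whenever $Y\equiv_s X^*$, we obtain
$$X\le_s Y\quad\text{and}\quad Y\le_r X.\tag{7}$$

Suppose $A\le_s X$. Then $A\le_s X^*$, so $Y=A\oplus X^*$ satisfies $Y\equiv_s X^*$. By (7), $A\le_r Y\le_r X$. Thus $\le_s$ is contained in $\le_r$, and by symmetry the two relations are equal. Now (7) says that $X^*\equiv_r X$ for all $X$. ∎

In particular, $\mathcal D_{tt}$ and $\mathcal D_{wtt}$ are rigid.

**Proof of Corollary C.** Let $r$ be the tt or wtt system and let $C$ be a real. The maps $X\mapsto\Phi(X\oplus C)$, for $\Phi\in r$, form a closed iterative system: in compositions and iterations, carry $C$ along as a second coordinate. Its degree structure is isomorphic to the cone above $\deg_r C$, and its least degree is $\{X:X\le_r C\}$. Apply Theorem B. ∎

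## 5. The bounded truth-table degrees

Let $\pi$ be an automorphism of $\mathcal D_{btt}$. The counting in the next proof is the standard lower bound argument for one-way communication.

**Lemma 5.1.** *If a tt-functional $f$ is good, then some localization $f^\alpha$ is a btt-functional.*

*Proof.* Apply Lemma 3.3 with $u(X_1,X_2)=X_1\wedge X_2$. We may take $U=[\alpha]$ and $V=[\beta]\times[\gamma]$, where the three strings have equal length. Substitute
$$G=\alpha z,\qquad\bar X=(\beta x,\gamma y),\qquad\bar X'=(\beta0^\omega,\gamma0^\omega).$$
For all reals $x,y,z$ this gives
$$f^\alpha(z+(x\wedge y))=\Theta\big(f(\alpha z),f(\beta x),f(\gamma y),f(\beta0^\omega),f(\gamma0^\omega)\big).\tag{8}$$
Here $\Theta$ is a btt-functional, say with at most $c$ queries per output bit.

Fix $p$, and put
$$\varphi(z)=f^\alpha(z)(p),\qquad\varphi_x(z,y)=\varphi(z+(x\wedge y)).$$
By (8), the function $\varphi_x$ is determined by at most $c$ bits of $f(\beta x)$, at positions depending only on $p$. So there are at most $2^c$ different functions $\varphi_x$.

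Let $\delta_n$ be the characteristic function of $\{n\}$. Call $n$ *relevant* if $\varphi(z+\delta_n)\ne\varphi(z)$ for some $z$. For relevant $n$, the function $\varphi_{\delta_n}$ depends on $y(n)$ and on no other bit of $y$. Distinct relevant positions therefore give distinct functions, so there are at most $2^c$ relevant positions.

From $p$ we can compute a truth table for $\varphi$ and delete its irrelevant positions. Hence $f^\alpha$ is a btt-functional. ∎

**Proof that $\mathcal D_{btt}$ is rigid.** Proposition 4.4, applied to $\pi^{-1}$, gives $X^*\le_{tt}X$ for every $X$. We claim that the degree-invariant set
$$\mathcal B=\{X:X^*\not\le_{btt}X\}$$
is meager.

If not, a single tt-functional is correct on a nonmeager subset of $\mathcal B$. Localizing, we get a tt-functional $f$ such that $S_f\cap\mathcal B$ is thick. Take $\alpha$ from Lemma 5.1, and take $X=\alpha z\in S_f\cap\mathcal B$. Then
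$$X^*\equiv_{btt}f^\alpha(z)\le_{btt}z\le_{btt}X,$$
a contradiction. This proves the claim.

Now fix any $X$. For comeager many $G$, neither $G$ nor $X+G$ lies in $\mathcal B$, and so
$$X^*\le_{btt}G^*\oplus(X+G)^*\le_{btt}X\oplus G.$$
By Lemma 2.1, $X^*\le_{btt}X$. Thus $\pi(\mathbf x)\le\mathbf x$ for all $\mathbf x$. The same holds for $\pi^{-1}$, so $\pi$ is the identity. ∎

## 6. The arithmetic degrees

Let $\pi$ be an automorphism of $\mathcal D_a$. We will code a real into a matrix whose entries can all be read by one arithmetic operator, with no iteration of that operator.

Fix the functions $f_j$ of Lemma 3.1. Each is at most two-to-one. By Corollary 3.2 applied to $\pi^{-1}$, also fix a Borel function $e$, a dense $G_\delta$ set $D$ on which $e$ is continuous and injective, and a thick set $S$ such that
$$e(Y)^*\equiv_a Y\qquad(Y\in S).\tag{9}$$

We need two auxiliary parameters. The first lets us read information through every $f_j$. The second lets us extract arbitrary natural numbers from values of $e$.

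### 6.1. Reading through the functions $f_j$

Let $\Sigma=\{0,1,2,3\}$. Using a computable enumeration of $\Sigma^{<\omega}$, regard a real $G$ as a function $\Sigma^{<\omega}\to2$. Define $w_G:\Sigma^\omega\to2^\omega$ by
$$w_G(c)(n)=G(c\restriction n).$$

**Lemma 6.1.** *For comeager many $G$, every map $f_j\circ w_G$ is continuous and injective.*

*Proof.* Let $D'$ be a dense $G_\delta$ set on which all the $f_j$ are continuous, and put
$$R=\{(x,y)\in D'\times D':f_j(x)\ne f_j(y)\text{ for all }j\}.$$
This set is Borel, and its section at any $x\in D'$ omits only countably many points of $D'$. So $R$ is comeager. It suffices to show that, for comeager many $G$, we have $(w_G(c),w_G(c'))\in R$ whenever $c\ne c'$.

Fix a dense open set $O\subseteq(2^\omega)^2$ and $l\in\omega$. Since $R$ contains a countable intersection of such sets $O$, it is enough to show that
$$\{G:(w_G(c),w_G(c'))\in O\text{ whenever }c\restriction l\ne c'\restriction l\}$$
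has dense interior.

Suppose $G$ has been specified on $\Sigma^{<n}$, where $n\ge l$. For each $\rho\in\Sigma^n$, this determines a string $\tau_\rho=w_G(c)\restriction n$, common to all $c\supset\rho$. Go through the finitely many ordered pairs $\rho\ne\rho'$, extending the strings so that $[\tau_\rho]\times[\tau_{\rho'}]\subseteq O$. Pad them to a common length $m$, and specify
$$G(\eta)=\tau_{\eta\restriction n}(|\eta|)\qquad(n\le|\eta|<m).$$
Every $G$ with these values lies in the required set. ∎

### 6.2. Extracting numbers from $e$

A *labelling* is a function $h:2^{<\omega}\to\omega\cup\{\square\}$, where $\square$ is a blank. As an oracle, $h$ is identified with its graph. For a real $x$, let $\theta_h(x)$ be the finite or infinite sequence of nonblank values among $h(x\restriction0),h(x\restriction1),\dots$, indexed from $0$.

**Lemma 6.2.** *If $B\not\le_a Q$, there is a labelling $h$ such that:*

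1. *$B\not\le_a Q\oplus h$;*
2. *for every $\sigma$ there is $l_0$ such that, for all $l\ge l_0$ and all $n$, some $Y\in[\sigma]\cap D$ has $\theta_h(e(Y))(l)=n$.*

*Proof.* We use a form of Kumabe–Slaman forcing. A *condition* is a pair $(t,F)$. Its *stem* $t$ is a labelling of $2^{<m}$ for some $m$, called the height, and $F$ is a finite set of reals. Put $(t',F')\le(t,F)$ if:

* $t'\supseteq t$ and $F'\supseteq F$;
* every node of $\operatorname{dom}t'\setminus\operatorname{dom}t$ that is an initial segment of a member of $F$ is labelled $\square$.

Two conditions $(t,F)$ and $(t,F')$ with the same stem have the common extension $(t,F\cup F')$.

We take a descending sequence of conditions meeting countably many dense sets, described below, and let $h$ be the union of its stems. First require that the heights tend to infinity. This is possible because any stem can be extended by blanks.

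*Forcing.* Use the language of arithmetic with predicates for $Q$ and the graph of $h$, and with logical symbols $\neg,\vee,\exists$.

* An atomic sentence not mentioning $h$ is forced if it is true.
* $(t,F)$ forces $h(\eta)=b$ if $\eta\in\operatorname{dom}t$ and $t(\eta)=b$.
* A disjunction or existential sentence is forced if some disjunct or numerical instance is forced.
* A condition forces $\neg\varphi$ if none of its extensions forces $\varphi$.

Forcing persists under extension. For each sentence $\varphi$, the conditions forcing $\varphi$ or forcing $\neg\varphi$ are dense, and we meet all these sets. By induction on sentences, a sentence is then true of $h$ exactly when some condition in the sequence forces it.

*Definability.* Put
$$\Delta_\varphi=\{t:(t,F)\text{ forces }\varphi\text{ for some }F\}.$$
We claim that, for each formula $\varphi(\bar n)$, the relation $t\in\Delta_{\varphi(\bar n)}$ is arithmetic in $Q$. We use induction on $\varphi$. The atomic, disjunctive and existential cases are immediate. For negation, note that
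$$(t,F)\text{ forces }\neg\varphi\iff\text{no }t'\in\Delta_\varphi\text{ satisfies }(t',F)\le(t,F).\tag{10}$$
Indeed, the stem of any extension forcing $\varphi$ is such a $t'$. Conversely, if $(t',F')$ forces $\varphi$ and $(t',F)\le(t,F)$, then $(t',F\cup F')$ extends $(t,F)$ and forces $\varphi$.

For fixed $t,t',k$, the $k$-tuples $F$ of reals with $(t',F)\not\le(t,F)$ form a clopen set $C(t,t',k)\subseteq(2^\omega)^k$. A code for this set is computable from $t,t',k$. By (10) and compactness,
$$t\in\Delta_{\neg\varphi}\iff\exists k\ \ \forall\text{ finite }E\subseteq\Delta_\varphi\quad\bigcap_{t'\in E}C(t,t',k)\ne\varnothing.$$
This is arithmetic in $\Delta_\varphi$, uniformly in the number parameters. The claim follows.

*Property 1.* Fix a formula $\varphi(n)$. Consider the conditions that force $\varphi(n)$ for some $n\notin B$, or force $\neg\varphi(n)$ for some $n\in B$. We show that they are dense.

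Suppose $(t,F)$ has no such extension. If $n\notin B$, then $(t,F)$ forces $\neg\varphi(n)$, so $t\in\Delta_{\neg\varphi(n)}$. If $n\in B$, then $t\notin\Delta_{\neg\varphi(n)}$, because conditions with the same stem are compatible. Hence
$$B=\{n:t\notin\Delta_{\neg\varphi(n)}\}\le_a Q,$$
a contradiction. Meeting these dense sets, one for each $\varphi$, ensures property 1.

*Property 2.* For each $\sigma$, fix $Y_\sigma\in[\sigma]\cap D$ and put $x_\sigma=e(Y_\sigma)$. Given $\sigma,l,n$, consider the conditions $(t,F)$ with $x_\sigma\in F$ such that either

* (i) $t$ has more than $l$ nonblank labels along $x_\sigma$, or
* (ii) for some $Y\in[\sigma]\cap D$, the nonblank label of $t$ with index $l$ along $e(Y)$ exists and equals $n$.

These conditions are dense. To see this, start with any condition and add $x_\sigma$ to $F$. Let $m$ be the height of $t$, and let $v$ be the number of its nonblank labels along $x_\sigma$. If $v>l$, then (i) holds, so assume $v\le l$.

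The set $D$ has no isolated points, and $e$ is continuous and injective on $D$. So there is $Y\in[\sigma]\cap D$ with $e(Y)\restriction m=x_\sigma\restriction m$ and $e(Y)\notin F$. All sufficiently long initial segments of $e(Y)$ lie outside $\operatorname{dom}t$ and are initial segments of no member of $F$. Extend $t$ by labelling $l-v+1$ of them with $n$ and all other new nodes with $\square$. The resulting extension satisfies (ii).

Meet these dense sets too. Since $x_\sigma$ eventually enters $F$, the labelling $h$ has only finitely many nonblank labels along $x_\sigma$, say $l_0$. For $l\ge l_0$, alternative (i) never holds in our sequence, so (ii) is achieved for every $n$. This is property 2. ∎

### 6.3. Decoding

**Lemma 6.3.** *Suppose $G$ satisfies the conclusion of Lemma 6.1 and $h$ has property 2 of Lemma 6.2. Then $Z\le_a(Z\oplus G\oplus h)^*$ for every $Z$.*

*Proof.* Put $P=Z\oplus G\oplus h$, and write $\theta(Y)=\theta_h(e(Y))$. Each set $\{Y\in D:\theta(Y)(l)=n\}$ is relatively open in $D$. By property 2, the set
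$$D_1=\{Y\in D:\theta(Y)\text{ is infinite}\}$$
is therefore a dense $G_\delta$, and $\theta$ is continuous on it.

Define $\chi:\omega^2\to\Sigma$ by
$$\chi(n,n')=\begin{cases}Z(n)&\text{if }n'=n,\\2&\text{if }n'=n+1,\\3&\text{otherwise.}\end{cases}$$
For $Y,Y'\in D_1$, let
$$c(Y,Y')=\big(\chi(\theta(Y)(l),\theta(Y')(l))\big)_{l\in\omega},\qquad x(Y,Y')=w_G(c(Y,Y')).$$
The real $x(Y,Y')$ is computable from $P\oplus e(Y)\oplus e(Y')$. So if $Y,Y'\in S\cap D_1$, then (9) gives
$$x(Y,Y')^*\le_a P^*\oplus Y\oplus Y'.$$
Some $f_j$ is correct at $x(Y,Y')$. Hence, for some $j$ and some arithmetic operator $\Phi$,
$$f_j\big(w_G(c(Y,Y'))\big)=\Phi(P^*,Y,Y').\tag{11}$$

For fixed $j,\Phi$, equation (11) defines a Borel subset of $D_1^2$. These sets cover the nonmeager set $(S\cap D_1)^2$. So we can fix $j,\Phi,\sigma,\tau$ such that (11) holds on a set $E\subseteq D_1^2$ that is comeager in $[\sigma]\times[\tau]$.

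Fix $l$ large enough for property 2 at both $\sigma$ and $\tau$. The map $f_j\circ w_G$ is a continuous injection of a compact space. So there are $q$ and a function $\rho:2^q\to\Sigma$ such that $c(l)=\rho(f_j(w_G(c))\restriction q)$ for all $c\in\Sigma^\omega$. For $(Y,Y')\in E$ we obtain
$$\chi\big(\theta(Y)(l),\theta(Y')(l)\big)=\rho\big(\Phi(P^*,Y,Y')\restriction q\big).\tag{12}$$

For a real $H$ with columns $H_i$, put $Y_i=\sigma H_{2i}$ and $Y'_i=\tau H_{2i+1}$. For comeager many $H$:

* every pair $(Y_i,Y'_k)$ lies in $E$;
* the $Y_i$ are dense in $[\sigma]$, and the $Y'_k$ are dense in $[\tau]$.

Fix such an $H$, and put $a_i=\theta(Y_i)(l)$ and $b_k=\theta(Y'_k)(l)$. By density and the choice of $l$, each of the sequences $(a_i)$ and $(b_k)$ takes every value in $\omega$. By (12), the matrix
$$\Gamma(i,k)=\chi(a_i,b_k)$$
is arithmetic in $P^*\oplus H$, since the single operator $\Phi$ gives all its entries.

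Finally, $\Gamma$ computes $Z$. Start from a fixed index $i$ with $a_i=0$. Given an index $i$ with $a_i=n$, proceed as follows.

1. Search for $k$ with $\Gamma(i,k)\in\{0,1\}$. This entry is $Z(n)$.
2. Search for $k'$ with $\Gamma(i,k')=2$. Then $b_{k'}=n+1$.
3. Search for $i'$ with $\Gamma(i',k')\in\{0,1\}$. Then $a_{i'}=n+1$, and we repeat with $i'$.

All searches succeed because both sequences are onto $\omega$. Thus $Z\le_a P^*\oplus H$ for comeager many $H$. By Lemma 2.1, $Z\le_a P^*$. ∎

**Proof that $\mathcal D_a$ is rigid.** Fix $Z$, and choose $B$ with $B^*\equiv_a Z$. Suppose $B\not\le_a Z$.

By Lemma 2.1, we can choose $G$ as in Lemma 6.1 with $B\not\le_a Z\oplus G$. Lemma 6.2 then gives a labelling $h$ with property 2 such that $B\not\le_a Z\oplus G\oplus h$. But Lemma 6.3 gives
$$B^*\equiv_a Z\le_a(Z\oplus G\oplus h)^*,$$
and hence $B\le_a Z\oplus G\oplus h$. This is a contradiction.

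So $\pi^{-1}(\mathbf z)\le\mathbf z$ for every $\mathbf z$. The same argument for the automorphism $\pi^{-1}$ gives $\pi(\mathbf z)\le\mathbf z$. Therefore $\pi$ is the identity. ∎

This completes the proof of Theorem A.
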